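# Distributed synthesis with causal memory is decidable exactly on weakly chordal architectures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the architectures on which the control problem for Zielonka automata with causal memory is decidable. If the intersection graph of the channels is weakly chordal, the problem is decidable for all monadic second-order objectives on finite and infinite plays. Otherwise it is undecidable, even for termination. In particular, it is undecidable on a ring of five processes, which answers a question of Gimbert.

## 1. Introduction

In the distributed control problem, finite-state processes synchronise on shared actions. Each process has a controller that sees its causal past and may block some actions. One asks whether the controllers can enforce a given objective.

### Previous results

Decidability is known in the following cases.

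- Series-parallel alphabets, with recognisable conditions on finite behaviours (Gastin, Lerman and Zeitoun [5]).
- Connectedly communicating plants (Madhusudan, Thiagarajan and Yang [12]).
- Tree architectures, with local reachability objectives (Genest, Gimbert, Muscholl and Walukiewicz [6]) or local ω-regular objectives (Muscholl and Walukiewicz [13]). In 2026, Lehaut, Muscholl and Piterman [11] extended this to tree-like architectures, which correspond to chordal dependence graphs.
- Decomposable games, including all four-process games, with the termination objective (Gimbert [7, 8]).

Gimbert [8] proved undecidability with six processes. For Petri games, Hannibal [9] likewise obtained decidability with four players and undecidability with six.

The conclusion of [7] singles out two open cases: the ring of five processes, and weakly connectedly communicating plants. To my knowledge both have remained open, as has the classification of the decidable architectures.

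### New results

An *architecture* is a family $\mathcal H$ of nonempty subsets, called *channels*, of a finite set of processes. Its graph $G(\mathcal H)$ has the channels as vertices, two being adjacent when they intersect.

A *hole* is an induced cycle of length at least five. An *antihole* is an induced subgraph whose complement is such a cycle. A graph with no hole and no antihole is *weakly chordal*.

**Theorem 1.** Let $\mathcal H$ be an architecture.

- **(a)** If $G(\mathcal H)$ is weakly chordal, control over $\mathcal H$ is decidable for all monadic second-order (MSO) objectives.
- **(b)** Otherwise, control over $\mathcal H$ is undecidable for the termination objective.

Weakly chordal graphs strictly include the chordal graphs and the cographs (the series-parallel alphabets). They can be recognised in polynomial time [17]. The objectives in (a) are global and may concern infinite plays.

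**Corollary 2.**

1. Termination control is undecidable on every ring of at least five processes. MSO control is decidable on every architecture with at most four processes.
2. Suppose the channels are the edges of a network graph, together with any singletons. Then control, for termination or for MSO objectives, is decidable if and only if every 2-connected subgraph of the network has at most four vertices.
3. On the five-process ring, termination control remains undecidable for plants in which no play contains nine actions of one process that are all concurrent with nine actions of another.

The plants in item 3 are vacuously weakly connectedly communicating, so both questions of [7] have negative answers.

We use the process-based control model of [7, 8]. We do not treat the action-based model of [5]. Results that restrict the plant rather than the architecture, such as [12], are not subsumed.

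### Method and credit

One step of our proof has a parallel in the approach of Castellan, Clairambault, Rideau and Winskel [2]. They treat a strategy as a causal structure and ask which of its causal links survive asynchronous forwarding and hiding. Their deadlock-free lemma short-circuits causal chains that pass through a forwarder.

We work on the architecture. We take two adjacent channels and delete the causal link between them. Under a graph condition, every relevant causal chain through the link can be short-circuited (Lemma 7), and the game can be transferred to the smaller graph. In a weakly chordal graph, all edges can be deleted in this way. No theorem of [2] is needed.

Committing to a finite summary of a local strategy is an idea from [6, 13]. The undecidability proof simulates a machine on a hyperbolic tessellation, in the tradition of Robinson [15]. Chalopin and Chepoi [3] used hyperbolic geometry to obtain a grid-free event structure with undecidable MSO theory. Checking concurrent answers in a later synchronisation follows [8].

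## 2. Definitions and tools

### Traces

Let $G$ be a finite simple graph, whose vertices we call *letters*. Two letters are *dependent* if they are equal or adjacent. A *trace* over $G$ is a finite or countable poset of *events*, labelled by letters, such that:

- **(T1)** every past ${\downarrow}e=\{e':e'\le e\}$ is finite;
- **(T2)** events with dependent letters are comparable;
- **(T3)** if one event covers another, their letters are dependent.

Traces are taken up to isomorphism. A *prefix* is a down-closed subset. A trace is *prime* if it has a greatest event, its *top*. Finite traces are equivalently words modulo commutation of independent letters.

MSO formulas use the order and the labels. Since a trace is a finite union of chains of type at most $\omega$, MSO can express that a set of events is finite, and the parity of its size.

### Control

A *plant* over $\mathcal H$ gives each process finitely many states, an initial state and a set of final states. It has finitely many actions, each controllable or uncontrollable. Each action has a domain in $\mathcal H$ and a deterministic partial transition function on the states of that domain. A *play* is a trace of actions that can be executed from the initial states, where actions are dependent when their domains intersect.

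The *view* of a process is the past of its latest event, and is initially empty. A *controller* assigns a set of allowed actions to each process and view. A play is *consistent* if each controllable action in it was allowed by all its participants. The controller *wins* if every maximal consistent play satisfies the objective.

The *termination* objective requires the play to be finite and to end with every process in a final state. By König's lemma, a controller that wins for termination has finitely many consistent plays, as in the definition of [8].

### Games

We use an intermediate model, close to that of [1]. A *game* on $G$ consists of finite nonempty sets of inputs $I_a$ and outputs $O_a$ for each letter $a$, and an MSO sentence $\varphi$.

In an *input trace*, each $a$-event carries an element of $I_a$. A *decorated* trace carries outputs as well. A *strategy* $\sigma$ maps each prime input trace with top letter $a$ into $O_a$. It decorates an input trace $t$ by giving each event $e$ the output $\sigma({\downarrow}e)$. Call the result $t^\sigma$.

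The strategy *wins* if $t^\sigma\models\varphi$ for every finite or infinite input trace $t$. Two games are *equivalent* if both or neither have a winning strategy.

**Lemma 3.** If games on $G(\mathcal H)$ are decidable, then so is MSO control over $\mathcal H$.

*Proof.* The inputs at a channel are the actions with that domain; add a never-enabled action if there are none. An output lists the set of actions that each participant allows next.

Fix the sets allowed at the empty view. Strategies then describe exactly the controllers with these initial choices. Let $\varphi$ say that if the input trace is a maximal consistent play, it satisfies the objective.

This is expressible in MSO. A run is a labelling of events by states. Maximality says that no action whose participants all have finitely many events is enabled and permitted after their last events. Finally, try each of the finitely many initial choices. ∎

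### Results used

**(F1) Composition** (Shelah [16]). Write $\operatorname{tp}$ for the MSO theory of quantifier rank $q$, called the *type*. There are finitely many types. From $\varphi$ one can compute $q\ge2$ and an MSO sentence $\varphi^*$ with the following property. Substitute a nonempty labelled poset $Q_p$ for each element $p$ of a poset $P$, forming the lexicographic sum. The result satisfies $\varphi$ if and only if $P$, labelled by the types $\operatorname{tp}Q_p$, satisfies $\varphi^*$.

**(F2) Rabin's theorem** [14]. The MSO theory of the full tree of any fixed finite branching degree is decidable.

**(F3) Backwards translation** (see [4]). Suppose a structure is defined by MSO formulas with set parameters inside a fixed number of copies of another. Then its MSO properties translate effectively into MSO properties of the original structure and the parameters.

**(F4) Zielonka's theorem** [18]. Every regular language of finite traces, and hence every MSO-definable one, is effectively recognised by a complete deterministic asynchronous automaton with the prescribed action domains. Acceptance is by a set of global states.

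**(F5) Two-pairs.** A *two-pair* consists of two nonadjacent vertices such that every induced path between them has exactly two edges. Every non-complete weakly chordal graph has a two-pair (Hayward, Hoàng and Maffray [10]). Joining a two-pair by an edge preserves weak chordality (Spinrad and Sritharan [17]).

## 3. Decidability

Call an edge $xy$ of $G$ *removable* if the letters dependent on $x$ or on $y$ can be partitioned into sets $A\ni x$ and $B\ni y$ such that every letter of $A$ is adjacent to every letter of $B$.

**Lemma 4.** A weakly chordal graph $G$ with at least one edge has a removable edge $xy$ such that $G-xy$ is weakly chordal.

*Proof.* The complement $\overline G$ is weakly chordal and not complete. Take a two-pair $x,y$ in $\overline G$ and delete their common neighbours in $\overline G$. What remains is the set of letters dependent in $G$ on $x$ or $y$.

In this subgraph of $\overline G$, no path joins $x$ to $y$, since a shortest one would be induced and have more than two edges. Let $A$ be the component of $x$ and let $B$ be the rest. The last assertion is (F5). ∎

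Fix a removable edge $xy$ with its partition $A,B$. We transform any game on $G$ into an equivalent game on $G-xy$, in two steps (Propositions 6 and 10).

### 3.1 Segments and blocks

In a trace over $G$, the events labelled $x$ or $y$ are *link events*. They form a chain. All other events are *outer*. Let $V(e)$ be the set of outer events in ${\downarrow}e$.

A *segment* is a maximal set of link events with the same value of $V$. It is an interval of the link chain. Its first event is its *leader* and the others are *followers*. Outer events and leaders are called *active*. We use three facts.

- **(S1)** Whether $e$ is active depends only on ${\downarrow}e$.
- **(S2)** The past of a follower consists of the past of its leader and the followers of its segment up to itself. So it covers only the preceding link event.
- **(S3)** Every leader other than the first covers an outer event that is below no earlier link event.

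The first two are immediate. For (S3), let $k$ be the link event preceding the leader $e$, and take a maximal element of $V(e)\setminus V(k)$.

An *observer* of a segment $Z$ is an event outside $Z$ that lies above some event of $Z$. By (S2), an observer is below no event of $Z$. So (T2) gives:

- **(O)** An observer whose letter depends on $a\in\{x,y\}$ lies above all $a$-events of $Z$.

A minimal observer covers an event of $Z$, so its letter is in $A\cup B$. Minimal observers are pairwise incomparable. Hence their letters are all in $A$ or all in $B$. Define the *head* of $Z$ as follows.

- If these letters are in $B$, the head consists of the followers that are at or below some $x$-event of $Z$.
- If they are in $A$, use $y$ in place of $x$.
- If there are no observers, the head is empty.

The remaining followers form the *tail*. Nonempty heads and tails are called *blocks*.

**Lemma 5.** Let $t$ be a trace over $G$.

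1. An event outside a block that is above (below) one event of the block is above (below) all of them.
2. If $e$ is active, the blocks of the trace ${\downarrow}e$ are exactly the blocks of $t$ that meet ${\downarrow}e$.

*Proof.* (1) The statement for "below" follows from (S2). For "above", only observers of the segment $Z$ need attention. By symmetry, assume that the minimal observers have letters in $B$.

By (O), the minimal observers lie above all $x$-events of $Z$. So does every observer, which therefore lies above the whole head.

The tail consists of $y$-events. Take a chain of covers from a tail event to an observer. Its first event outside $Z$ covers a $y$-event. By (O), it lies above the whole tail.

(2) The segments of ${\downarrow}e$ are the nonempty intersections of ${\downarrow}e$ with segments of $t$. Suppose ${\downarrow}e$ meets a block of $Z$. Then $e$ is an observer of $Z$, so ${\downarrow}e$ contains a minimal observer. Thus the same case of the definition applies in ${\downarrow}e$ and in $t$, say the first. By the proof of (1), ${\downarrow}e$ contains all $x$-events of $Z$, and all or none of the tail. ∎

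### 3.2 Shortening the segments

A trace is *short* if every segment has at most three events. A game is *short* if its objective holds on all traces that are not short, and does not depend on the outputs of followers.

**Proposition 6.** From a game $\Gamma$ on $G$ one can compute an equivalent short game $\Gamma_1$ on $G$.

*Proof.* Let $\varphi$ be the objective of $\Gamma$, and take $q,\varphi^*$ from (F1). Since $q\ge2$, the type of a word determines which letters occur in it, whether it is finite, and its last letter if it has one.

**Plans.** Put $W=(\{x\}\times I_x)\cup(\{y\}\times I_y)$. A *plan* $\pi$ assigns to each word in $W^+$ an output for its last letter. It turns each $w\in W^+\cup W^\omega$ into a decorated word $\pi[w]$. For finite $u$, let $\pi_u(v)=\pi(uv)$. Define

$$
T(\pi)=\{\operatorname{tp}\pi[w]: w\in W^+\cup W^\omega\},
$$

$$
S(\pi)=\{(\operatorname{tp}\pi[u],\,T(\pi_u)) : u\in W^+\cup W^\omega\},
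$$

where $T(\pi_u)=\emptyset$ for infinite $u$. Call $S(\pi)$ the *summary* of $\pi$.

There are finitely many candidate summaries. The existence of a plan with a given summary is an MSO statement about the tree $W^*$. By (F2), the set of summaries is therefore computable.

**The game $\Gamma_1$.** Outer letters keep their inputs and outputs. At $x$ and $y$, an input is an old input, a type $\tau$, or a pair $(\tau,R)$ of a type and a set of types. In the last two cases the event *announces* $\tau$. An output at $x$ or $y$ is an old output together with a summary.

A decorated trace is *legal* if the following hold.

- **(L1)** It is short, and leaders have old inputs.
- **(L2)** The first follower of a segment has an input $(\tau,R)$ belonging to the leader's summary. The second follower has as input a type in $R$.
- **(L3)** A follower announcing $\tau$ is comparable with every event whose letter depends on a letter occurring in $\tau$. If $\tau$ is a type of finite words, their last letter is the follower's letter. Otherwise the follower is maximal.

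Legality is MSO-definable and is inherited by prefixes.

The objective $\varphi_1$ says that if the trace is legal, then $\varphi^*$ holds. Here each follower is labelled by its announced type, and each active event by the type of the one-element poset carrying its letter, input and old output.

So a legal trace satisfies $\varphi_1$ exactly when substituting decorated words of the announced types for its followers, and erasing summaries, yields a model of $\varphi$. The game $\Gamma_1$ is short.

**From $\Gamma$ to $\Gamma_1$.** In a legal trace, substituting words of the announced types yields a trace over $G$. Indeed, (T1) holds because infinite words replace only maximal events. (T2) is ensured by (L3). (T3) follows from (S2) and the condition on last letters.

Let $\sigma$ win $\Gamma$. Given an input trace $s$ of $\Gamma_1$, we define its outputs, and an input word for each follower, by induction on the order. Write $E(p)$ for the input trace obtained from a legal prefix $p$ by substituting these words.

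The legality of ${\downarrow}e$ does not depend on the output of $e$. If ${\downarrow}e$ is illegal, use a default output. Otherwise proceed as follows.

- An active event $e$ has old output $\sigma(E({\downarrow}e))$. A leader $e$ also outputs $S(\pi)$, where $\pi(w)=\sigma(E({\downarrow}e)\,w)$.
- A first follower with input $(\tau,R)$ is assigned a word $u$ with $\operatorname{tp}\pi[u]=\tau$ and $T(\pi_u)=R$, where $\pi$ is the plan of its leader.
- A second follower with input $\tau'$ is assigned a word $v$ with $\operatorname{tp}\pi_u[v]=\tau'$.

These words exist by (L2). Select them by fixed choice functions, and give followers default outputs. Everything assigned to $e$ depends only on ${\downarrow}e$, so this defines a strategy $\sigma_1$.

Suppose $s^{\sigma_1}$ is legal. In $E(s)$, an active event $e$ of $s$ has past $E({\downarrow}e)$. By (S2), an event substituted in the segment of a leader $\ell$ has past $E({\downarrow}\ell)\,w$, where $w$ is the corresponding prefix of $uv$ (or of $u$). Hence $E(s)^\sigma$ is obtained from $s^{\sigma_1}$ by substituting words of the announced types. It satisfies $\varphi$, so $s^{\sigma_1}\models\varphi_1$.

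**From $\Gamma_1$ to $\Gamma$.** Let $\sigma_1$ win $\Gamma_1$. Fix a plan $\pi^S$ for each summary $S$.

Given an input trace $t$ of $\Gamma$, collapse each block to a single event. By Lemma 5(1), this gives a poset $\hat t$ over which $t$ is a lexicographic sum. Label a finite block by its last letter and an infinite block by its first.

Then $\hat t$ is a trace. Conditions (T1) and (T2) are inherited. For (T3), a block covers only a link event by (S2), and an outer event that covers a block covers its last event in $t$. The remaining covers either join link events or are covers in $t$. The followers of $\hat t$ are exactly the blocks.

Assign inputs and outputs to $\hat t$ inductively. Outputs are given by $\sigma_1$, and active events keep their inputs. Suppose a leader outputs the summary $S$, and put $\pi=\pi^S$. Its first block, spelling $u$, gets the input $(\operatorname{tp}\pi[u],T(\pi_u))$. Its second block, spelling $v$, gets the input $\operatorname{tp}\pi_u[v]$.

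The resulting trace is legal, with (L3) following from Lemma 5(1) and (T1).

Now decorate $t$. Active events take their old outputs from $\hat t$, and followers use the plan $\pi^S$ of their leader. By Lemma 5(2), the output and summary of an active event depend only on its past in $t$. The same then holds for the output of a follower. So we have defined a strategy $\sigma$.

The trace $t^\sigma$ arises from the legal trace $\hat t^{\,\sigma_1}$ by substituting words of the announced types. Hence it satisfies $\varphi$. ∎

### 3.3 Deleting the edge

For a trace $t$ over $G$, define a trace $t^\circ$ over $G-xy$ on the same events. Its order $\le^\circ$ is generated by the pairs $e<e'$ of $t$ whose letters are dependent in $G-xy$.

**Lemma 7 (short-circuit lemma).** If $g$ is outer, $e$ is active and $g<e$, then $g<^\circ e$.

*Proof.* By induction on the size of the interval $[g,e]$, we may assume that no outer event lies strictly between $g$ and $e$. We may also assume that their letters are independent. The events strictly between them then form a nonempty chain of link events. Its least element $k$ covers $g$.

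Suppose $e$ is outer. The letters of $g$ and $e$ lie in $A\cup B$ and are independent, so they lie on the same side, say $B$. Both are then adjacent to $x$. If some intermediate event is an $x$-event, it connects $g$ to $e$ in $t^\circ$. Otherwise all intermediate events are $y$-events, and the whole chain survives in $t^\circ$.

Suppose $e$ is a leader, say with letter $y$. The letter of $g$ is not adjacent to $y$, so it lies in $B$ and $k$ is an $x$-event. By (S3), $e$ covers an outer event $h\not\le k$. In particular $h\not\le g$. If the letter of $h$ is in $A$, then $h$ is comparable with $g$. If it is in $B$, then $h$ is comparable with $k$. Either way $g<h<e$, contrary to our assumption. ∎

List the link events as $k_1<k_2<\cdots$.

**Lemma 8.** In a short trace, if $k_{i+8}$ exists, there is an outer event $h$ with $k_i<h<k_{i+8}$.

*Proof.* Nine consecutive link events include three leaders. Two of these, $\ell<\ell'$, have the same letter. By (S3), $\ell'$ covers an outer event $h\not\le\ell$. The letters of $h$ and $\ell$ are dependent, so $\ell<h<\ell'$. ∎

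Now let $W$ be the set of link letters paired with their inputs in a given short game. The *fresh word* of an event $e$ is the word over $W$ spelled by those link events $k\le e$ that lie below no outer event $h<e$. In a short trace it has length at most eight, by Lemma 8.

**Lemma 9.** In a short input trace, ${\downarrow}e$ is determined by the poset $V(e)\cup\{e\}$ labelled with letters, inputs and fresh words.

*Proof.* For $g$ in this poset, let $K(g)$ be the word spelled by the link events in ${\downarrow}g$. It is the longest of the words $K(h)$ with $h<g$ outer, followed by the fresh word of $g$. (Use the empty word if there is no such $h$.) So all the words $K(g)$ are determined by induction.

The events of ${\downarrow}e$ are those of $V(e)$ and the positions of $K(e)$. The order within each of these two sets is known. If $g$ is outer and its letter depends on that of $k_i$, then $k_i<g$ when $i\le|K(g)|$, and $g<k_i$ otherwise. These pairs generate the order. ∎

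**Proposition 10.** From a short game $\Gamma_1$ on $G$ one can compute an equivalent game $\Gamma_2$ on $G-xy$.

*Proof.* Outputs are unchanged. An input of $\Gamma_2$ consists of an input of $\Gamma_1$, a word in $W^{\le8}$, and a bit. Call an event *marked* if it is outer or its bit is 1.

A *reading* of an input trace $s$ of $\Gamma_2$ is a short input trace $t$ of $\Gamma_1$ whose active events are exactly the marked events of $s$, such that each marked event $e$ satisfies the following:

- its letter and its $\Gamma_1$-input are the same in $s$ and $t$;
- its fresh word in $t$ is the word it carries in $s$;
- the set $V(e)$ of outer events at or below it is the same in $s$ and $t$.

If $s$ is decorated, a reading inherits the outputs of the marked events, and its followers get default outputs. The objective $\varphi_2$ says that *every reading satisfies the objective $\varphi_1$ of $\Gamma_1$.*

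**The objective is MSO-definable.** In a reading, the leaders are ordered by strict inclusion of their sets $V$, and these sets are available in $s$. To specify a reading, give two further pieces of data:

- for each leader, the word of its at most two followers;
- for each outer event $g$, the number $d(g)$ of link events $k$ with $V(k)\subseteq V(g)$ and $k\not<g$.

The events counted by $d(g)$ are consecutive in the link chain. If there were nine of them, Lemma 8 would put an element of $V(g)$ above the first, which is impossible. So $d(g)\le8$, and all these data can be coded by finitely many set parameters.

The order of the reading is then definable. The order on outer events comes from $s$. The order on link events comes from that of the leaders. An outer event is below a link event when it belongs to the set $V$ of the corresponding leader. Finally, $k<g$ holds exactly when $V(k)\subseteq V(g)$ and at least $d(g)$ later link events $k'$ satisfy $V(k')\subseteq V(g)$.

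Thus fixed formulas with parameters define every reading inside three copies of $s$. By (F3), we can write the sentence: for all parameters, if the structure so defined is a reading, then it satisfies $\varphi_1$.

**From $\Gamma_1$ to $\Gamma_2$.** Let $\sigma_1$ win. Whenever $e$ is a marked event of a trace $s$ with a reading $t$, set
$$\sigma_2({\downarrow}_s e)=\sigma_1({\downarrow}_t e).$$
By Lemma 9, ${\downarrow}_t e$ is determined by ${\downarrow}_s e$, so this is well defined. Use default outputs elsewhere. Every reading of $s^{\sigma_2}$ agrees with $\sigma_1$ on its active events, and so satisfies $\varphi_1$.

**From $\Gamma_2$ to $\Gamma_1$.** Let $\sigma_2$ win. For a short input trace $t$, annotate each event of $t^\circ$ with its fresh word in $t$ and a bit saying whether it is active in $t$. By Lemma 7, $t$ is a reading of this annotated trace.

The annotated past of $e$ in $t^\circ$ depends only on its past in $t$. So we may define $\sigma_1({\downarrow}_t e)=\sigma_2({\downarrow}_{t^\circ}e)$, with default outputs on primes that are not short. Then $t^{\sigma_1}\models\varphi_1$ for every short $t$. On the other traces, $\varphi_1$ holds automatically. ∎

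### 3.4 Proof of Theorem 1(a)

By Lemma 3, it suffices to decide games on a weakly chordal graph. By Lemma 4 and Propositions 6 and 10, we can delete its edges one at a time until none remain.

On an edgeless graph, a trace is a disjoint union of words, at most one for each letter. A strategy is a tuple of plans $\pi_a$, one for each letter $a$. By (F1), it wins if and only if $\varphi^*$ holds on every antichain obtained by choosing a set of letters and, for each chosen letter $a$, a type in $T(\pi_a)$.

By (F2), the possible sets $T(\pi_a)$ can be computed. A finite search now decides the game. ∎

## 4. Undecidability

Fix a hole or antihole $\Sigma$ in $G(\mathcal H)$. Let $M$ be a deterministic Turing machine started on a blank, right-infinite tape, which never moves off the left end. We construct a plant that has a winning controller if and only if $M$ halts. In §§4.1–4.3, all traces are finite and have no inputs.

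### 4.1 Circles of traces

For $n\ge5$, let $\overline{C_n}$ have the letters $\mathbb Z_n$, with $i$ independent of $i-1$ and $i+1$ only. A trace is *reduced* if no event covers an event with the same letter. Let $L_m$ be the set of reduced traces of length $m\ge1$. We call them the *nodes of level $m$*.

The letters of the maximal events of a node $u$ are pairwise independent. So they form a set $\max u$ of the form $\{i\}$ or $\{i,i+1\}$. Write $\mathrm{lo}$ and $\mathrm{hi}$ for its two ends.

The trace $ua$ is reduced exactly when $a\notin\max u$. These traces are the *children* of $u$. In increasing order they are

$$\operatorname{first}(u)=u\,(\mathrm{hi}+1),\quad u\,(\mathrm{hi}+2),\quad\dots,\quad u\,(\mathrm{lo}-1)=\operatorname{last}(u).$$

We have
$$\max(ua)=\{a\}\cup(\max u\cap\{a-1,a+1\}).$$
So the first and last children are not prime, and all the others are prime. A prime node has $n-3\ge2$ prime children.

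A prime node of level at least two has one parent. A non-prime node $t\,i\,(i+1)$ has two: it is the last child of $t\,(i+1)$ and the first child of $t\,i$.

**Lemma 11.** Every non-prime node has a prime parent.

*Proof.* If neither $t\,(i+1)$ nor $t\,i$ is prime, then $\max t$ contains both $i+2$ and $i-1$. For $n\ge5$ these letters are distinct and dependent, which is impossible. ∎

Write $u\to v$ when $\operatorname{last}(u)=\operatorname{first}(v)$. By the description of parents, this is a permutation of each level. Let $\operatorname{succ}$ be this permutation on odd levels, and its inverse on even levels.

**Lemma 12.** The permutation $\operatorname{succ}$ is a single cycle on each $L_m$. Along the cycle on $L_{m+1}$, the prime nodes appear grouped by parent, with the parents in their cyclic order on $L_m$. Each group is in increasing order for odd $m$ and in decreasing order for even $m$.

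*Proof.* On $L_1$ we have $i\to i-1$, which is a single cycle.

Suppose $u_1\to\cdots\to u_j\to u_1$ lists $L_m$. For each $u_i$ in turn, list its children in increasing order, omitting the last. This lists every node of $L_{m+1}$ once.

Since $\operatorname{last}(u_i)=\operatorname{first}(u_{i+1})$, any two cyclically consecutive entries have the form $ua$ and $u(a+1)$. For such entries,
$$\operatorname{last}(u(a+1))=u\,(a+1)\,a=\operatorname{first}(ua).$$
So $\to$ traverses the list backwards. The alternation in the definition of $\operatorname{succ}$ now gives all the claims. ∎

### 4.2 A colouring that simulates $M$

Let $\Delta$ consist of the tape symbols, the state–symbol pairs, and two new symbols $\#$ and $\top$. Define $\delta:\Delta^3\to\Delta$ as follows.

- If one of $l,c,r$ is $\top$ or contains the halting state, then $\delta(l,c,r)=\top$.
- Otherwise, if $c=\#$, then $\delta(l,c,r)=\#$.
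- Otherwise, $\delta(l,c,r)$ is the next content of a tape cell $c$ with neighbours $l$ and $r$, reading $\#$ as a blank. On triples with several heads, it is the blank.

Let $b$ be the blank and $\iota$ the initial head cell. Define cyclic words $w_m$, starting from $w_1=\#\,\iota\,b$. To obtain $w_{m+1}$, apply $\delta$ at every position of $w_m$, then insert $b$ before $\#$ if $\#$ is still present.

Until $M$ halts, $w_m$ is $\#$ followed by the first $m+1$ cells at time $m-1$. So $\top$ never appears if $M$ does not halt. If $M$ halts, $\top$ appears and spreads left to $\#$. The length then stays constant, and eventually every symbol is $\top$.

A *colouring* gives each node $u$ a triple $(l(u),c(u),r(u))$ in $\mathcal C=\Delta\times(\Delta\cup\{\bot\})\times\Delta$, where $\bot$ is a padding symbol. Consider the following rules.

- **(R1)** On $L_1$, starting at the node $0$ and following $\operatorname{succ}$, the $c$-values are $\#,\iota,b,\bot,\dots,\bot$.
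- **(R2)** Let $v=\operatorname{succ}(u)$. Then $l(v)=c(u)$ if $c(u)\ne\bot$, and $l(v)=l(u)$ otherwise. Also $r(u)=c(v)$ if $c(v)\ne\bot$, and $r(u)=r(v)$ otherwise.
- **(R3)** Non-prime nodes have $c=\bot$. If $c(u)=\bot$, all prime children of $u$ have $c=\bot$. Otherwise put $\gamma=\delta(l(u),c(u),r(u))$. In the order of Lemma 12, the prime children of $u$ have $c$-values $b,\#,\bot,\dots$ if $\gamma=\#$, and $\gamma,\bot,\dots$ if $\gamma\neq\#$.

These rules determine exactly one colouring, level by level. Indeed, suppose the $c$-values on $L_m$, with $\bot$ omitted, spell $w_m$. Then (R2) forces $l$ and $r$ to be the nearest non-padding symbols on either side. By (R3) and Lemma 12, the $c$-values on $L_{m+1}$ spell $w_{m+1}$.

Call this colouring *correct*. It has the following property.

> $(*)$ If $M$ does not halt, no node has $l=\top$. If $M$ halts, all nodes of all sufficiently high levels have $l=\top$.

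**Encoding colourings by strategies.** Let outputs lie in $\mathcal C^3$. The output at a prime node $u$ proposes colours for $u$, $\operatorname{first}(u)$ and $\operatorname{last}(u)$.

A prime node takes its own proposal. A non-prime node $\operatorname{last}(u)=\operatorname{first}(v)$ takes the proposal of $u$ if $u$ is prime, and that of $v$ otherwise. By Lemma 11, every strategy defines a colouring. Every colouring arises in this way.

In a decorated reduced trace, the colour of each nonempty prefix can thus be read from one of its events. Let $\psi$ say that, for every nonempty prefix $p$:

- $c(p)$ is as prescribed by (R1) or (R3);
- if $p$ is not prime, its two parents satisfy (R2).

This is an MSO sentence, since prefixes are sets, and each check involves only a bounded number of events near the top of $p$ and the parity of $|p|$.

Any two consecutive nodes of a level are the parents of a node on the next level. Hence:

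> $(**)$ If a strategy satisfies $\psi$ on all nodes of level at most $j$, its colouring is correct on all levels up to $j-1$.

A strategy encoding the correct colouring satisfies $\psi$ on every reduced trace.

### 4.3 Holes, and stopping

If $\Sigma$ is an antihole, identify it with $\overline{C_n}$. Call all its letters *core letters*, and let $f$ be the identity on traces. This case includes the hole of length five.

Otherwise $\Sigma$ is a cycle $a_1,a_2,a_3,a_4,z_1,\dots,z_d$ with $d\ge2$. Contracting $z_1,\dots,z_d$ to a letter $z$ gives a five-cycle, which we identify with $\overline{C_5}$. Put $n=5$. Define a morphism $f$ from traces over $\overline{C_5}$ to traces over $\Sigma$ by
$$f(a_i)=a_i,\qquad f(z)=z_1\cdots z_{d-1}\,z_d\,z_{d-1}\cdots z_1.$$
It is well defined because independent letters have independent images. The core letters are $a_1,\dots,a_4$ and $z_d$, the last standing for $z$.

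In both cases, $\operatorname{core}(t)$ is the poset induced by $t$ on its events with core letters. Then
$$\operatorname{core}(f(s))=s.$$
Indeed, causal chains in $f(s)$ project to causal chains in $s$. Conversely, each dependent pair of $s$ gives a causal chain between the corresponding core events. For the letters $a_4$ and $z$, this chain uses one half of $f(z)$.

Call a trace $t$ over $\Sigma$ *tame* if:

- its core is a reduced trace over $\overline{C_n}$; and
- no three events with the same letter have the same core events in their pasts.

Prefixes of tame traces are tame. If $s$ is reduced then $f(s)$ is tame, because among any three $z_j$-events with $j<d$, the first and third are separated by a $z_d$-event.

The events with a given letter form a chain, so a tame trace satisfies
$$|t|\le 2|\Sigma|\,(|\operatorname{core}(t)|+1).\tag{1}$$

Use the outputs $O=\mathcal C^3\times\{\mathrm{go},\mathrm{stop}\}$ at every letter of $\Sigma$. Let $\theta$ be the MSO sentence saying that if $t$ is tame, then both of the following hold:

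1. $\operatorname{core}(t)\models\psi$.
2. If $t$ has a stop event, then $\operatorname{core}(t)$ has a nonempty prefix $p$ with $l(p)=\top$ and $|p|\le|\operatorname{core}(t)|-2$.

A trace $t$ is *live* for a strategy $\sigma$ if all stop events of $t^\sigma$ are maximal. Call $\sigma$ *good* if it has finitely many live traces and $t^\sigma\models\theta$ for each of them.

**Lemma 13.** A good strategy exists if and only if $M$ halts.

*Proof.* Suppose $M$ halts. By $(*)$, there is a level $m_0$ on which $l=\top$ everywhere. By (1), there is an $N$ such that every tame trace of length at least $N$ has at least $m_0+2$ core events.

At a core event $e$ with tame past, output the correct proposals for the prime node $\operatorname{core}({\downarrow}e)$. Use default proposals elsewhere. Output stop exactly when $|{\downarrow}e|\ge N$.

Every trace decorated by this strategy satisfies $\theta$. A live trace has at most $N$ events with each letter. So the strategy is good.

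Conversely, let $\sigma$ be good. The past of a core event $e$ in $f(s)$ lies within the prefix $f({\downarrow}_s e)$. So the outputs on the cores of the traces $f(s)$ define a strategy over $\overline{C_n}$, and hence a colouring.

There are finitely many live traces, and every level is nonempty. So there is a least $m$ such that $f(s)^\sigma$ has a stop event for some $s\in L_m$. For nodes $s'$ of smaller level, $f(s')$ is live and tame, so its core satisfies $\psi$. By $(**)$, the colouring is correct up to level $m-2$.

Let $e$ be a minimal stop event of $f(s)^\sigma$. Its past is live and tame. By condition 2, some prefix $p$ of $s$ with $1\le|p|\le m-2$ has $l(p)=\top$. This colour is correct, so $M$ halts by $(*)$. ∎

### 4.4 Proof of Theorem 1(b)

By (F4), compute an asynchronous automaton $\mathcal Z$ that accepts the finite decorated traces satisfying $\theta$. Its letter $(a,o)$ has the channel $a$ as domain. Since $\Sigma$ is connected, we can fix a walk $h_1,\dots,h_J$ in $\Sigma$ that visits all its channels.

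**The plant.** Processes outside $\bigcup\Sigma$ stay in a final state. Every other process stores a local state of $\mathcal Z$ and a mode. The modes are *ready* (the initial mode), *waiting for $a$*, *stopped* and *frozen*. A frozen process also stores an index in $\{1,\dots,J\}$ and a record of some local states of $\mathcal Z$. Unfrozen processes have index $0$.

There are three kinds of action.

- $\mathrm{request}_a$ is uncontrollable and has domain $a$. It requires all participants to be ready, and makes them wait for $a$.
- $(a,o)$ is controllable and has domain $a$. It requires all participants to be waiting for $a$, and performs the transition of $\mathcal Z$. The participants become stopped if $o$ says stop, and ready otherwise.
- $\mathrm{collect}_j$ is uncontrollable and has domain $h_j$. It requires that no participant is waiting and that their largest index is $j-1$. They all become frozen with index $j$. Each records the $\mathcal Z$-states of the participants, together with all their earlier records.

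The non-final states are the waiting states, and the states of index $J$ whose record is not an accepting global state of $\mathcal Z$.

The collect actions occur in order and at most once each. If nobody is waiting, the next one is enabled. Frozen processes take part only in collect actions. So the record after $\mathrm{collect}_J$ is the state reached by $\mathcal Z$ on all the actions $(a,o)$ of the play.

The requests of a play form a trace over $\Sigma$. Each answer $(a,o)$ immediately follows its request on all participants, and we regard it as the output of that event.

**A good strategy gives a winning controller.** Let $\sigma$ be good. A process waiting for $a$ allows only $(a,\sigma(p))$, where $p$ is the prime trace of requests in its view. All participants have the same view, so they agree.

The request trace of a consistent play is live. Hence consistent plays have bounded length. In a maximal one, nobody is waiting, so the collection is complete. Its record is accepting because $\sigma$ is good.

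**A winning controller gives a good strategy.** Define $\sigma$ by induction on prime traces. Let $p$ have top letter $a$. If an earlier event of $p$ has output stop, use a default output.

Otherwise, replace each earlier event by its request and answer, and replace the top by its request. By induction this is a consistent play, and it is the view of every process of $a$. These processes must all allow some common answer $(a,o)$, since otherwise they would remain waiting in every extension. Choose such an $o$ as $\sigma(p)$.

Each live trace now gives a distinct consistent play, so there are finitely many live traces. Appending $\mathrm{collect}_1\cdots\mathrm{collect}_J$ to such a play gives a maximal consistent play. Its record must be accepting, so the decorated trace satisfies $\theta$. Thus $\sigma$ is good.

By Lemma 13, the plant has a winning controller if and only if $M$ halts. The construction is effective and uses only channels of $\mathcal H$. ∎

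## 5. Proof of Corollary 2

In a hole or antihole, every vertex has two nonadjacent neighbours and at least two non-neighbours. The first property implies that each channel in it contains at least two processes.

**Item 1.** The channels of a ring of $n\ge5$ processes form a hole.

With at most four processes, a channel of size at least two is disjoint from at most one other such channel. So there is no hole or antihole.

**Item 2.** Suppose the network has a 2-connected subgraph with at least five vertices. If this subgraph contains a cycle of length at least five, the edges of that cycle form a hole.

Otherwise, take a longest cycle in it. Some vertex lies outside the cycle. By 2-connectivity, a path through that vertex joins two vertices of the cycle and is otherwise disjoint from it. The ends of the path are not consecutive on the cycle, since the cycle is longest. So they are opposite on a four-cycle, and the path has exactly two edges. This gives a subgraph $K_{2,3}$, whose six edges form the antihole $\overline{C_6}$.

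Conversely, let $\Sigma$ be a hole or antihole. Its channels are the edges of a connected subgraph $F$ of the network. By item 1, $F$ has at least five vertices. We show that it has no cut vertex.

Deleting a clique from $\Sigma$ leaves it connected. This is clear for holes. In $\overline{C_n}$, a disconnected induced subgraph consists of two or three consecutive letters. The remaining letters include two consecutive ones, so they do not form a clique.

The edges of $F$ at a vertex $v$ form a clique of $\Sigma$. Hence all edges of $F-v$ lie in one component. Any other component would be a single vertex attached only to $v$. Its edge would have pairwise adjacent neighbours in $\Sigma$, which is impossible. So $F$ is 2-connected.

**Item 3.** On the five-process ring, $f$ is the identity and we may take $J=5$. Let each process remember the channel of its last answer. Disable $\mathrm{request}_a$ when both participants remember $a$. This excludes exactly the requests that would make the request trace non-reduced.

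The reduction remains correct. A good strategy still gives a winning controller, and the converse direction of Lemma 13 uses only reduced traces.

A process takes part in at most five collect actions, and its other actions alternate between requests and answers. So any stretch containing nine of its actions contains two answers.

Two mutually concurrent such stretches would give mutually concurrent intervals $[e,e']$ and $[g,g']$ in a reduced trace, with $e<e'$ and $g<g'$. Each interval contains a covering pair, and hence two distinct letters. These four letters would form a four-cycle in the independence graph. That graph is a five-cycle, so this is impossible. ∎
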